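\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}
\title{Spheres and rapid decay for $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS subject classification: 20F65, 20E36, 43A15.}
\begin{abstract}
We show that the outer automorphism group of a free group of any finite
rank has the rapid decay property. It follows that the same holds for
$\Aut(F_n)$, and for every extension of a group with rapid decay by a
finitely generated nonabelian free group. The proof reduces the
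problem of counting triangles in $\Out(F_n)$ to the same problem in
stabilizers of spheres. Its main geometric ingredient is a polynomial
bound for the ambiguity of basepoints in projections to free factors.
\end{abstract}
\maketitle

\section{Introduction}

The large scale geometry of the mapping class group of a surface is
governed by subsurface projections \cite{MM00}. Behrstock and Minsky
\cite{BM11} used them to assign a \emph{centroid} to any three
markings. Two of the markings determine the centroid up to a number of
possibilities which is polynomial in their distance. They deduced that
mapping class groups have the \emph{rapid decay property}. A finitely
generated group $G$ has this property if there is a polynomial $P$ with
\[\|f*g\|_2\leq P(r)\,\|f\|_2\,\|g\|_2\]
for all $f,g\in\ell^2(G)$ such that $f$ is supported in the ball of
radius $r$.

Rapid decay was discovered for free groups by Haagerup \cite{Ha79}. It
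holds for hyperbolic groups \cite{Jo90,dlH88} and for coarse median
groups of finite rank \cite{Bo14}, and it fails for
$\mathrm{GL}_n(\mathbb Z)$ if $n\geq3$ \cite{Jo90}. We refer to
\cite{Sa15,Ch17,OS26} for the centroid method, for applications, and
for open cases.

\medskip
One well-known open case is the group $\Out(F_n)$ for $n\geq 3$. It has
exponential Dehn function \cite{BV12,HM13}, so it is not coarse median.
Its counterpart of the marking complex is the graph of simple sphere
systems in the connected sum $W_n$ of $n$ copies of $S^1\times S^2$.
Sphere systems can be projected into the complement of a sphere
\cite{HH15}, and more generally to a free factor $B$ \cite{BF14b}. As
Hamenst\"adt and Hensel \cite{HH15} point out, this yields a point of
$\Out(B)$, whereas a projection to $\Aut(B)$ depends on the choice of a
basepoint. This is a basic obstacle to transferring arguments from
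surfaces. Our main result is that their analytic consequence holds
nevertheless.

\begin{mainthm}\label{main}
For every $n$, the group $\Out(F_n)$ has the rapid decay property.
\end{mainthm}

Rapid decay passes to direct products and to finitely generated
subgroups \cite{Jo90}. The group $\Aut(F_n)$ embeds in
$\Out(F_{n+1})$, and for $n\geq2$ an extension $1\to F_n\to E\to Q\to1$
embeds in $\Aut(F_n)\times Q$. Thus we obtain

\begin{maincor}\label{ext}
The group $\Aut(F_n)$ has the rapid decay property. If $n\geq2$ and
$1\to F_n\to E\to Q\to 1$ is exact, where $Q$ is finitely generated and
has the rapid decay property, then so does $E$.
\end{maincor}

The proof of Theorem~\ref{main} rests on a quantitative solution of the
basepoint problem. Let $B$ be generated by a nonempty subset of the
standard basis of $F_n$, and let $x$ be any basis. Project a vertex $g$
of the Cayley tree of $x$ to the minimal $B$--invariant subtree. Let
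$\gamma_x(g)\in B$ record which translate of a fundamental domain
contains the projection (see Section~\ref{sec:proj}).

\begin{mainthm}\label{range}
There is a polynomial $P$, depending only on $n$, with the following
property. If $x$ and $y$ are images of the standard basis under
automorphisms of word length at most $r$, then
$\gamma_x(g)^{-1}\gamma_y(g)$ assumes at most $P(r)$ values as $g$
ranges over $F_n$.
\end{mainthm}

A Lipschitz bound for these values, as in \cite{HM13,HH15}, only gives
an exponential estimate for their number.

\medskip
We outline the proof of Theorem~\ref{main}. Rapid decay amounts to the
statement that a set of triangles in the group has at most
$P(r)\sqrt{N_1N_2N_3}$ elements, where $N_i$ is the number of values
taken by the $i$-th side. This inequality may be checked after freezing
any quantity which is a function of each of two sides. By induction on
the rank, we may also freeze a triangle in $\Aut(F_k)$, $k<n$, whose
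sides are functions of the corresponding sides of the original
triangle. Theorem~\ref{range} provides such triangles. We show that
after a bounded number of these steps there is a sphere in $W_n$ which
is determined by each of the three sides. This moves the problem to the
stabilizer of the sphere.

Several tools are adapted from earlier work. The folding paths are
those of Skora and Guirardel--Levitt \cite{GL07}, and the dichotomy in
Proposition~\ref{chain} is a version of the legal/illegal dichotomy of
Bestvina and Feighn \cite{BF14a}. The control of powers goes back to
Alibegovi\'c \cite{Al02}, and the use of straight-line programs for
automorphisms to Schleimer \cite{Sch08}. The induction step for
extensions is modelled on \cite{Jo90,Ga15}. From the theory of
compressed words we borrow attractors \cite{KP18}, the count of maximal
repeats \cite{PL19}, and random synchronizing sets \cite{KK19}.

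\medskip
Section~\ref{sec:prelim} collects facts about words and graphs. In
Section~\ref{sec:paths} we join two sphere systems by a short path of
spheres. Theorem~\ref{range} is proved in Section~\ref{sec:proj}.
Section~\ref{sec:triangles} sets up the counting argument, and
Section~\ref{sec:common} completes the proof of Theorem~\ref{main}.

\section{Preliminaries}\label{sec:prelim}

All objects depend on a parameter $r$. A quantity is \emph{bounded} if
it has a bound independent of $r$. \emph{Few} means at most
polynomially many in $r$, and a \emph{list} is a set with few elements.
In each statement, the constants and polynomials of the conclusion
depend only on $n$ and on those of the hypotheses.

\subsection{Small words}
A \emph{straight-line program} defines a word by a sequence of rules,
each of which produces a letter or concatenates two earlier words. The
\emph{size} of a reduced word is the least $s\geq2$ such that the word
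is defined by a program with at most $s$ rules and has no subword $u^s$
with $u\neq1$. A word is \emph{small} if its size is polynomially
bounded. We use the following facts.

\begin{enumerate}[(W1)]
\item A word of size $s$ has length at most $2^s$. The logarithm of the
number of such words is polynomial in $s$.
\item Subwords, inverses, and reduced products of few small words are
small. Free reduction increases the number of rules at most
polynomially \cite{Lo06,Sch08}.
\item Two occurrences of a word $v$ in a word $w$ of size $s$ start at
least $|v|/s$ apart. Hence, if $w$ is small and $w'$ is arbitrary, few
suffixes of $w$ are prefixes of $w'$. Indeed, those with length in
$[2^l,2^{l+1})$ give occurrences of one word of length $2^l$.
\item A small word has a list of \emph{break points}, which includes
its endpoints, such that any subword containing no break point also
occurs further to the left. These are the phrase boundaries of the
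Lempel--Ziv factorization \cite{Ry03}. In particular, every subword has
a copy which contains a break point.
\end{enumerate}

\subsection{Frames and spheres}
Let $F=F_n$ with $n\geq2$. A \emph{frame} $m$ is a marked graph all of
whose vertices have valence at least three, that is, the dual graph of
a simple sphere system in $W_n$. Its universal cover $T_m$ has edges of
length one and boundary $\partial F$. A \emph{word in $m$} is a reduced
edge path. A basis of $F$ defines a frame which is a rose.

We identify an essential \emph{sphere} $\sigma\subset W_n$ with its
dual tree $T_\sigma$, a free splitting of $F$ with one orbit of edges.
If $T_m$ collapses to $T_\sigma$, then $\sigma$ is an \emph{edge of
$m$}, and the edges of $T_m$ which survive are the
\emph{$\sigma$--edges}.

For an oriented segment $u$ in $T_m$, let $\partial^-u$ be the set of
ends behind its first edge and $\partial^+u$ the set of ends beyond its
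last edge. For another frame $x$, we call $u$ \emph{$x$--long} if some
edge of $T_x$ separates $\partial^-u$ from $\partial^+u$. Every line
which contains $u$ in $T_m$ then contains this edge in $T_x$.

A subgroup is \emph{small} if it is generated by boundedly many
elements which are small words in a fixed basis of $F$. A frame $m$
with a base vertex $o_m\in T_m$ is \emph{small} if the basis defined by
a maximal tree of $m$ consists of small elements. The \emph{closure} of
a subset of $F$ is the smallest free factor containing it. Since chains
of free factors have length at most $n$, it is the closure of at most
$n$ elements of the subset.

For a finitely generated subgroup $A\neq1$, let $T_m^A\subset T_m$ be
the minimal $A$--invariant subtree. Its \emph{natural vertices} are its
branch points. If $A$ is cyclic, we use instead the orbit of the point
closest to $o_m$. The natural vertices cut $T_m^A$ into \emph{natural
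edges}. Each of these is a bounded concatenation of subwords of the
generators of $A$, written in $m$. A maximal tree in $T_m^A/A$ defines
a basis $m|A$ of $A$. We choose it so that, up to conjugation in $A$,
it depends only on the labelled graph $T^A_m/A$.

\subsection{Transitions}
Let $\mathcal W$ be a bounded collection of small words in $m$, lifted
to paths in $T_m$, and let $v$ be a segment. An \emph{occurrence} of
$v$ is a translate $gv$ contained in some $w\in\mathcal W$, with either
orientation. The occurrences on $w$ are linearly ordered. Segments are
called \emph{disjoint} if they have no common edge.

Two occurrences $gv\subset w$ and $g'v\subset w'$ have \emph{the same
$j$--context} if $g^{-1}w\cap g'^{-1}w'$ contains, on each side of $v$,
$j$ translates of $v$ which are disjoint from $v$ and from each other.
Distinct occurrences $gv,g'v$ on one path are \emph{$j$--consecutive}
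if no occurrence strictly between them has the same $j$--context as one
of them. Their \emph{transition} is $g^{-1}g'$.

\begin{lemma}\label{transitions}
For bounded $j$ and $k$ there is a list of $k$--tuples of small
elements, depending on $\mathcal W$ but not on $v$, which contains a
conjugate of every $k$--tuple of transitions between $j$--consecutive
occurrences of $v$.
\end{lemma}

\begin{proof}
Let $\bar v$ be the intersection of the paths $g^{-1}w$ over all
occurrences $gv\subset w$. It has the same occurrences as $v$. We first
show that there are few possibilities for the word of $\bar v$.

Partition the occurrences by the letter preceding $\bar v$, and also by
the letter following it. Here each endpoint of a path counts as a new
letter. Both partitions are nontrivial, so some two occurrences are
separated by both. Apply (W4) to these two occurrences, extended by one
letter on each side. We find that the word of $\bar v$ is read on the
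intersection of two translates of paths in $\mathcal W$, each of which
has a break point within distance one of the intersection. If
$|\bar v|\geq8$, the intersection contains a subword of length
$2^l\geq|\bar v|/8$ at distance one from the first break point. There
are few such subwords. By (W3) each has few positions within distance
$|\bar v|+1$ of the second break point. These choices determine the
intersection.

Now fix $\bar v$; translating it only conjugates the transitions. The
\emph{type} of an occurrence is the word spanned by it and the $J$
nearest occurrences on each side, with the central one marked. An
occurrence with fewer than $J$ others on one side gets a type of its
own. By (W3) we can choose $J$ polynomially bounded so that
occurrences of equal type have the same $j$--context. There are few
types by (W3) and (W4).

Consider a pair of occurrences with no occurrence of either of their
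types in between. Replace the word spanned by the pair and its
neighbours by a copy which contains a break point. Then each member of
the pair is one of the few occurrences near this break point, or it is
the first occurrence of its type on one side of the break point or of
the other member. So there are few transitions. They are small by (W2).
\end{proof}

\subsection{Tilings}
Let $\Gamma$ be a graph with boundedly many edges, and let
$f:\Gamma\to m$ be a $\pi_1$--injective map which sends each edge to a
nontrivial word. We call the edges of $\Gamma$, and also their images,
\emph{tiles}. We give $\Gamma$ the pulled back metric. A path is
\emph{legal} if its image is reduced. If $f$ is a homotopy equivalence,
we call it a \emph{tiling} of $m$.

The map $f$ is a composition of at most $\vol(\Gamma)$ Stallings folds
of unit edges and an immersion. This gives the usual \emph{bounded
cancellation} estimate: if two points $p,q$ of the universal cover have
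the same image, then the image of $[p,q]$ stays within distance
$\vol(\Gamma)$ of that point. In particular, in a tiling of $m$, a
legal segment of length greater than $2\vol(\Gamma)+2$ is $m$--long.

\begin{lemma}\label{parse}
If the tiles are small, then a legal edge path in $\Gamma$ with small
image is a small word in the tiles.
\end{lemma}

\begin{proof}
The bound on powers is clear. Each use of a rule in a program for the
image corresponds to a subpath. By $\pi_1$--injectivity, this subpath
is determined by the rule and by its endpoints in $\Gamma$. If it
contains a vertex, there are few possible endpoints by (W3). The
sequence of full tiles in the subpath is the concatenation of those of
its two halves and at most one more tile. This is a program with few
rules.
\end{proof}

\begin{lemma}\label{sync}
There is a bounded number $N_0$ with the following property. Let
$S\to m$ be a tiling, and let $\alpha,\beta$ be legal paths in the
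universal cover $T_S$ with the same image $u_-u_0u_+$ in $T_m$. Suppose
that neither $u_-$ nor $u_+$ is a concatenation of $N_0$ subwords of
tiles met by $\alpha$ or $\beta$. Then $\alpha$ and $\beta$ coincide
over $u_0$.
\end{lemma}

\begin{proof}
It suffices to show that two legal paths which have the same image $u$
and do not meet cut $u$ into boundedly many subwords of their tiles.
Let $\Gamma\subset S$ be the union of the tiles which they meet. Let
$Y,Y'$ be the components of the preimage of $\Gamma$ which contain the
two paths. We claim that $|u|\leq2\vol(\Gamma)$.

If $Y=Y'$, apply bounded cancellation in $Y$ to the two initial points
and to the two terminal points. If $Y\neq Y'$, their stabilizers fix
distinct vertices of a free splitting, so they generate their free
product. Then apply bounded cancellation to the wedge of the two
quotient graphs, formed at the initial points of the paths.

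Thus both paths meet the longest tile of $\Gamma$ in boundedly many
intervals. Remove these from $u$ and use induction on the number of
tiles.
\end{proof}

\section{Paths of spheres}\label{sec:paths}

\begin{prop}\label{chain}
Let $x$ and $y$ be frames, and let $f:x\to y$ be a tiling with small
tiles and with a legal turn at each vertex. Then there are few frames
$x=m_0,m_1,\dots,m_N=y$ and spheres $\sigma_1,\dots,\sigma_N$ with the
following properties.
\begin{enumerate}[i)]
\item The map $f$ factors as $m_0\to m_1\to\dots\to m_N$. After a
bounded subdivision of $y$, each map $m_i\to y$ is a tiling with small
tiles.
\item The sphere $\sigma_i$ is a longest tile of both $m_{i-1}$ and
$m_i$.
\item There is a bounded number $K$ such that every segment of
$T_{m_{i-1}}$ or $T_{m_i}$ with $K$ $\sigma_i$--edges is $x$--long or
$y$--long. If the segment is legal, it is $y$--long.
\end{enumerate}
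\end{prop}

\begin{proof}
For $t\geq0$, identify points $p,q\in T_x$ if $f(p)=f(q)$ and
$f([p,q])$ lies in the ball of radius $t$ about $f(p)$. By
\cite[Section~3]{GL07} the quotients $T_t$ are simplicial trees which
form a continuous path from $T_x$, with the pulled back metric, to
$T_y$. Every point of $T_t$ lies on a legal line. So $T_t$ is minimal
and its natural edges are legal. Let $V_t$ be the volume of $T_t/F$.
The branch points and the images of the vertices of $x$ cut $T_t/F$
into boundedly many \emph{pieces}. Each piece reads a subword of a tile
of $x$, whose endpoints need not be vertices of $y$. Hence the natural
edges are small.

\smallskip
We claim that few spheres arise as a longest natural edge of some
$T_t$. Such an edge contains a piece $E$ of length comparable to $V_t$.
Let $R$ be the power of two in $[V_t,2V_t)$. Let $X$ be the preimage in
the graph $x$ of a point in the middle third of $E$. This finite set
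determines the sphere.

Suppose that two points in tiles of $x$ have neighbourhoods of radius
$3R$, within their tiles, which read the same word. Then they have the
same image in $T_t/F$. Indeed, by bounded cancellation two legal paths
with the same image which do not meet have length at most $2V_t$. By
(W4), the set $X$ is therefore determined by its intersection with the
$4R$--neighbourhood $Z$ of the break points. After moving the point of
$E$ slightly, we may assume that $X$ contains a point $p$ from a fixed
grid in $Z$ whose mesh is comparable to $R$. There are few pairs
$(R,p)$. For a fixed pair, all points of $X$ read the same word as $p$
on a neighbourhood of size comparable to $R$. By (W3), $Z$ contains few
such points. Finally, the class of $p$ increases with $t$. This proves
the claim.

Each sphere is a longest edge for a closed set of times. Let $t_0=0$,
and let $\sigma_1$ be longest at $t_0$. Let $t_i$ be the last time at
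which $\sigma_i$ is longest. Unless $T_{t_i}=T_y$, some sphere
$\sigma_{i+1}$ is longest both at $t_i$ and at a later time. The frames
$m_i=T_{t_i}/F$ satisfy i) and ii).

\smallskip
To prove iii), let $u=[P,Q]\subset T_t$ be a segment which is not
$x$--long. We may shorten $u$ so that $P$ and $Q$ are midpoints of its
first and last edge. The convex hulls of $\partial^-u$ and
$\partial^+u$ in $T_x$ have a common point $o$. Let $o'$ be the
projection to $u$ of the image of $o$. We show that $[P,o']$ is legal.

Assume $o'\neq P$. The point $o$ lies on a line with both ends in
$\partial^-u$. So $o\in[p,p']$ for two preimages $p,p'$ of $P$, and
$f([p,o])$ lies in the ball of radius $t$ about $f(p)$. Cut the path
$f|_{[p,o]}$ at the last passage through each edge of the geodesic
$[f(p),f(o)]$. The parts between these passages are loops. The first is
based at $f(p)$, and each of the others stays beyond its basepoint as
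seen from $f(p)$. So they have radius at most $t$, and they close up in
$T_t$. This shows that $[P,o']$ is legal. The same holds for $[o',Q]$.

Since $T_t/F$ has at most $3n-3$ natural edges, a bounded number of
longest edges have total length greater than $2V_t+2$. Now iii) follows
from bounded cancellation.
\end{proof}

A basis of $F$ is \emph{adapted} to a nonseparating sphere if it
consists of a basis of a vertex group and a stable letter. It is
adapted to a separating sphere if it is the union of bases of two
adjacent vertex groups. A \emph{small move} on a basis is a signed
permutation, a conjugation by a small word, or a \emph{slide}
$e\mapsto ew$, where $w$ is a small word in the basis elements other
than $e$. The next result is related to the compressed folding
algorithm of Linton \cite{Li23}.

\begin{prop}\label{moves}
A basis which consists of small words is obtained from the standard
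basis by few small moves.
\end{prop}

\begin{proof}
We use induction on $n$, the case $n=1$ being trivial. Conjugate by the
common prefix of the words and their inverses, and apply
Proposition~\ref{chain}. By Lemma~\ref{parse}, the map
$m_{i-1}\to m_i$ sends edges to small words. Both frames have maximal
trees which define bases adapted to $\sigma_i$, and a change of maximal
tree is a bounded product of moves. Two bases adapted to one sphere
differ by a conjugation, a signed permutation, automorphisms of the
vertex groups, and at most two slides. All the words involved are
bounded products of subwords of the words expressing one basis in the
other, so they are small. Apply the induction hypothesis to the vertex
groups. A conjugation of one vertex group is a conjugation of $F$
followed by boundedly many slides and inversions.
\end{proof}

If $h\in F\setminus\{1\}$, we measure the overlap of a path with the
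axis of $h$ in \emph{periods}, that is, in multiples of the translation
length. We identify $g\in F$ with the point $go_m$.

\begin{cor}\label{small}
Let $m,m'$ be small frames.
\begin{enumerate}[i)]
\item For $\xi,\xi'\in F\cup\partial F$ and $h\neq1$, the overlaps of
$[\xi,\xi']$ with the axis of $h$ in $T_m$ and in $T_{m'}$ differ by
few periods.
\item An element is small in $m$ if and only if it is small in $m'$.
\item The closure of a small subgroup is small. If $B$ is a small free
factor, then $m|B$ extends to a small basis of $F$. An element of $B$
is small if and only if it is small as a word in $m|B$.
\end{enumerate}
\end{cor}

\begin{proof}
For i) it suffices to consider one small move. A conjugation moves the
finite endpoints along a small word. A slide $e\mapsto ew$ preserves
the tree $T_\sigma$ dual to $e$. If $h$ is hyperbolic in $T_\sigma$,
the overlap can be read off in $T_\sigma$ up to a bounded number of
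periods. Otherwise the axis of $h$ lies in the tree of a vertex group.
This tree is unchanged, and the endpoints of its intersection with
$[\xi,\xi']$ either stay fixed or move along $w^{\pm1}$.

Part i) bounds the powers in ii). The programs are obtained by
substitution along the moves, followed by (W2).

The based Stallings graph of a subgroup maps onto that of its closure.
So each natural edge of the latter is a subword of a generator of the
subgroup, and the closure is small. By \cite[Theorem~1.1]{Pu14}, the
Stallings graph of a free factor can be turned into the subrose which
it covers by repeatedly identifying two vertices and folding, in such a
way that each step adds one basis element. The new element is a product
of two embedded paths, so it is small. The last assertion of iii) now
follows from ii).
\end{proof}

The proof also shows that automorphisms of word length at most $r$ send
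the standard basis to a small basis.

\section{Projections with basepoint}\label{sec:proj}

Let $B\neq1$ be a small free factor, and let $m$ be a small frame.
Choose a fundamental domain for $T_m^B$ which consists of boundedly
many natural vertices and open natural edges, joined to $o_m$ by small
words. For a point $\xi$ of $T_m$ or of $\partial F\setminus\partial B$,
the \emph{gate} $\gamma_m(\xi)\in B$ is the element whose translate of
the fundamental domain contains the projection of $\xi$ to $T_m^B$.

We write $\beta\approx\beta'$ if $\beta^{-1}\beta'$ belongs to a list of
small elements which depends only on the frames and subgroups under
consideration. Up to $\approx$, gates do not depend on the fundamental
domain. Theorem~\ref{range} is a special case of the following.

\begin{theorem}\label{gates}
If $x,y$ are small frames, then $\gamma_x(\xi)\approx\gamma_y(\xi)$ for
all $\xi\in F\cup(\partial F\setminus\partial B)$.
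\end{theorem}

The \emph{run} of a path in $T_m^B$ is the union of the natural edges
of $T_m^B$ which the path contains. We record it as an edge path in
$T_m^B/B$.

\begin{lemma}\label{runs}
Let $w$ be a small word in $m$, and let $A\neq 1$ be a small subgroup.
\begin{enumerate}[i)]
\item Fix a point of $w$. Up to the action of $B$, there are few lifts
of $w$ for which this point lies in $T^B_m$ and which contain a natural
vertex of $T_m^B$.
\item The lifts of $w$ have few different runs. If $[p,q]$ is a lift of
$w$, then $\gamma_m(p)\approx\gamma_m(q)$.
\item Let $g\in F$, let $B_0=gAg^{-1}\cap B$, and let $p,q$ be natural
vertices of $gT_m^A$. If $B_0=1$, or if $p$ and $q$ have the same
projection to $T_m^{B_0}$, then $\gamma_m(p)\approx\gamma_m(q)$. The
list does not depend on $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The path from the given point to the nearest natural vertex on the lift
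is an overlap of a subword of $w$ with a natural edge. By (W3) it has
few possible lengths. Its length and the natural edge determine the
lift up to $B$. This proves i). For ii), extend the intersection of a
lift with $T^B_m$ by one letter on each side, and replace it by a copy
which contains a break point. Then apply i).

To prove iii), call a natural edge of $gT_m^A$ \emph{crossing} if it is
contained in $T_m^B$ and contains a natural vertex of $T_m^B$. We
regard it as a translate of one of boundedly many fixed natural edges
of $T^A_m$. By i), the crossing edges for all $g$ form few $B$--orbits.
If $e$ and $\beta e$ are crossing edges for the same $g$, with
$\beta\in B$, then $\beta\in B_0$. If moreover both project to the same
point of $T_m^{B_0}$, then $\beta=1$.

Hence $[p,q]$ contains few crossing edges. Also, the subpath from the
first to the last of them is determined, up to $B$, by the orbits of
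these two edges. The first and the last natural edge of $[p,q]$ which
meet $T_m^B$ are handled by ii). The parts of $[p,q]$ between these
edges and the crossing edges lie in single natural edges of $T_m^B$.
So $\gamma_m(p)^{-1}\gamma_m(q)$ takes few values, each of which is a
product of few small elements.
\end{proof}

Fix an element $h$ of bounded length which lies in no proper free
factor. If $B\neq F$ and $h'$ is a small conjugate of $h^{\pm1}$, then
parts ii) and iii) with $A=\langle h'\rangle$ give
\begin{equation}\label{ray}
\gamma_m(gh'^{\infty})\approx\gamma_m(g)\qquad\text{for all }g\in F.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{gates}]
We use induction on $n$. The case $B=F$ is clear, and if $B$ is cyclic
we apply Corollary~\ref{small}~i) to $[1,\xi]$. Assume that $B$ is
proper and not cyclic. Gates are locally constant on
$\partial F\setminus\partial B$. So by \eqref{ray} it suffices to treat
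translates $\xi$ of $h^\infty$. These cross every sphere infinitely
often.

\smallskip
\emph{Step 1: a special frame.} Choose small elements $c_j$ which
complete a basis of $B$ to a basis of $F$. Let $V$ be a natural vertex
in the fundamental domain of $T_y^B$. Form a graph $S_y$ by attaching
loops to $T_y^B/B$ at $V$, and map them to the paths $[V,c_jV]$. This
is a small frame, and it is a tiling of $y$ with a legal turn at each
vertex. Collapsing the subgraph $T_y^B/B$ yields a free splitting which
does not depend on $y$. The edge through which $\xi$ leaves the vertex
fixed by $B$ determines its gate in $S_y$. Hence
$\gamma_{S_x}(\xi)\approx\gamma_{S_y}(\xi)$, and we may assume that
$x=S_y$.

Let $m_i$, $\sigma_i$ and $K$ be as in Proposition~\ref{chain}. All
paths in $T^B_x$ are legal. So the minimal subtrees of $B$ in all the
trees $T_{m_i}$ are identified with a single tree $T^B$.

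\smallskip
\emph{Step 2: edges near a natural vertex.} Fix $i$ and put
$\sigma=\sigma_i$. Let $e_0$ be a $\sigma$--edge near the base vertex of
$m_i$. Call a vertex of $T_\sigma$ \emph{special} if it is the image of
a natural vertex of $T^B$. Let $p,p'\in\{x,m_{i-1},m_i,y\}$. We claim
that
\begin{equation}\label{near}
\gamma_p(g)\approx\gamma_{p'}(g)\quad\text{if $ge_0$ is within distance
$2K$ of a special vertex.}
\end{equation}

Let $g_1e_0,\dots,g_ke_0=ge_0$ be the edge path from a nearest special
vertex. A vertex fixed by a nontrivial element of $B$ is special. So
the stabilizer $A_l$ of the common vertex of $g_le_0$ and $g_{l+1}e_0$
meets $B$ trivially. The points $g_lo_p$ and $g_{l+1}o_p$ are joined to
natural vertices of $T_p^{A_l}$ by translates of fixed small words.
Lemma~\ref{runs} gives $\gamma_p(g_l)\approx\gamma_p(g_{l+1})$, and
likewise for $p'$. Thus we may assume that $ge_0$ contains a special
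vertex.

There are boundedly many $B$--orbits of special vertices. So we may fix
the vertex and its stabilizer $A$, which is small. Then $g=\alpha g_*$,
where $\alpha\in A$ and $g_*$ is one of at most two fixed small
elements. By Lemma~\ref{runs}~ii) we may replace $go_p$ by
$\alpha q_p$, where $q_p$ is a fixed natural vertex of $T_p^A$. Put
$B_0=A\cap B$. If $B_0=1$, then $\gamma_p(\alpha q_p)\approx1$ by
Lemma~\ref{runs}~iii), and the same holds for $p'$.

Otherwise $B_0$ is carried by a subgraph of $T^B/B$. So it is a small
free factor of $A$, and its gate map $\gamma^0_p$ agrees with
$\gamma_p$ on $T_p^{B_0}$ up to $\approx$. Apply Lemma~\ref{runs}~iii)
to $\alpha q_p$ and its projection to $T_p^{B_0}$, and apply the
induction hypothesis to $B_0\leq A$. This gives
\[\gamma_p(\alpha q_p)\approx\gamma_p^0(\alpha q_p)\approx
\gamma_{p'}^0(\alpha q_{p'})\approx\gamma_{p'}(\alpha q_{p'}),\]
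which proves \eqref{near}.

\smallskip
\emph{Step 3: a dichotomy.} We show that for each $\xi$ there is
$p\in\{x,y\}$ with
\begin{equation}\label{dich}
\gamma_{m_{i-1}}(\xi)\approx\gamma_{m_i}(\xi)\approx\gamma_p(\xi).
\end{equation}
Let $v$ be the projection of $\xi$ to the image of $T^B$ in $T_\sigma$.

Suppose that $v$ has distance greater than $K$ from all special
vertices. In $T_{m_{i-1}}$ and $T_{m_i}$, the point $\xi$ then projects
into one natural edge of $T^B$, with at least $K$ $\sigma$--edges on
either side. Both sides are legal and hence $y$--long. So $\xi$
projects into the same natural edge in $T_y$, and \eqref{dich} holds
with $p=y$.

Otherwise let $ge_0$ be the $K$-th edge of the ray from $v$ to $\xi$.
The segment from $v$ to $ge_0$ is $p$--long for $p=m_{i-1}$, for
$p=m_i$, and for one $p\in\{x,y\}$. For these three frames, an edge of
$T_p$ separates $\partial B$ from the ends beyond $ge_0$. So these ends
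all have the same gate. One of them is $gh'^\infty$, where $h'$ is one
of two fixed small conjugates of $h^{\pm1}$. By \eqref{ray} we get
$\gamma_p(\xi)\approx\gamma_p(g)$, and \eqref{near} gives \eqref{dich}.

\smallskip
There are few indices $i$, so one list serves for all of them. Since
$m_0=x$ and $m_N=y$, it follows from \eqref{dich} that for each $\xi$
there is an $i$ with
$\gamma_x(\xi)\approx\gamma_{m_{i-1}}(\xi)\approx\gamma_{m_i}(\xi)
\approx\gamma_y(\xi)$.
\end{proof}

\section{Counting triangles}\label{sec:triangles}

Let $G$ be one of the groups $F_k$, $\Aut(F_k)$, $\Out(F_k)$. An
automorphism is \emph{small} if it sends the standard basis to small
words. An outer automorphism is small if it has a small representative.
A \emph{triangle} is a triple $(x,y,z)\in G^3$ up to left
multiplication. Its \emph{sides} are
\[a=x^{-1}z,\qquad b=x^{-1}y,\qquad c=y^{-1}z.\]
Let $\Delta$ be a nonempty set of triangles with small sides. Let
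$N_a,N_b,N_c$ be the numbers of values which the sides take on
$\Delta$, and put
\[\mu(\Delta)=\frac{|\Delta|^2}{N_aN_bN_c}.\]
We say that $G$ has \emph{few triangles} if $\mu(\Delta)$ is always
polynomially bounded. A \emph{refinement} of $\Delta$ is a subset
$\Delta'$ such that $\mu(\Delta)/\mu(\Delta')$ is polynomially bounded.
A bounded number of successive refinements is a refinement. Since
$\mu=1$ for a single triangle, $G$ has few triangles if every $\Delta$
can be refined to a single triangle.

Suppose that some quantity is attached to each triangle in $\Delta$. We
say that it is \emph{known to} a side if, on $\Delta$, it is a function
of that side.

\begin{lemma}\label{refine}
Each of the following can be achieved by a refinement.
\begin{enumerate}[i)]
\item A quantity which lies in a list depending only on one side
becomes known to that side.
\item A quantity which is known to two sides becomes constant.
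\item Suppose that $H$ has few triangles. To each element of $\Delta$
attach a triangle in $H$ with small sides, which are known to $a$, $b$
and $c$ respectively. Then this triangle becomes constant.
\end{enumerate}
\end{lemma}

\begin{proof}
For i), enumerate the lists and keep the triangles with the most
frequent index. For ii), let $\Delta^t$ be the level sets of a quantity
known to $a$ and $b$, and let $M=\max\mu(\Delta^t)$. By the
Cauchy--Schwarz inequality,
\[|\Delta|\leq\sum_t\sqrt{MN_a^tN_b^tN_c}\leq\sqrt{MN_aN_bN_c}.\]

For iii), consider the fibres of the three maps which send a side in
$G$ to the corresponding side in $H$. By (W1) and i), we may keep only
those triangles for which these fibres have sizes in $[l_a,2l_a)$,
$[l_b,2l_b)$ and $[l_c,2l_c)$, for fixed numbers $l_a,l_b,l_c$. Up to a
polynomial factor, at most $\sqrt{N_aN_bN_c/l_al_bl_c}$ triangles in
$H$ then occur. The most frequent one defines a refinement.
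\end{proof}

By part i) we may always assume that the same alternative of a case
distinction holds for all triangles in $\Delta$.

The next statement does not follow from Haagerup's inequality, since
small words may be exponentially long.

\begin{prop}\label{free}
The group $F_k$ has few triangles.
\end{prop}

\begin{proof}
Let $s$ bound the size of the sides. For each power of two $L\leq2^s$,
there is an inversion invariant set of \emph{marked} words of length
$L$ such that every word $w$ of size at most $s$ has the following two
properties. Each subword of $w$ of length $2L$ contains a marked word,
and $w$ contains few distinct marked words. Indeed, a subword of length
$2L$ has at least $L/s$ distinct subwords of length $L$ by (W3). By
(W4), $w$ has at most $2(L+1)$ of them per break point. Mark each pair
$\{v,v^{-1}\}$ independently with probability $\min(1,Q/L)$, where $Q$
is a large polynomial in $s$. By Chernoff's bound and (W1), both
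properties hold for all $w$ with positive probability.

A triangle spans a tripod in the Cayley tree, with centre $o$. For each
side consider the distance from $o$ to its nearest break point, and let
$d$ be the largest of these three numbers. If $d<4s$, then each side
has few possibilities for the position of $o$, and we put $o'=o$.

Otherwise choose a power of two $L$ with $d/8s<L\leq d/4s$. We may
assume that $L$ is constant. After renaming the vertices, $d$ is
attained on the side $[x,y]$, read from $x$ to $y$. The
$d/2$--neighbourhood of $o$ in this side also occurs further to the
left, shifted by at least $d/s\geq4L$. Hence the $2L$--neighbourhood
$I$ of $o$ in $[x,y]$ has a copy in $[x,o]$. Choose marked words
$v\subset I\cap[x,o]$ and $v'\subset I\cap[o,y]$. Let $o'$ be the
endpoint of $v'$ which is closer to $y$.

By (W3), each side contains few occurrences of marked words within
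distance $2d$ of a break point. So $[x,y]$ and $[y,z]$ have few
possibilities for the position of $o'$, and $[x,z]$ has few
possibilities for the position of $v$. The word from $v$ to $v'$ is a
subword of $[x,z]$ of length at most $4L$ which begins and ends with a
marked word. By (W3) and (W4), $[x,z]$ has few such subwords. So it
also has few possibilities for $o'$.

In both cases, after refinement, each of $x^{-1}o'$, $y^{-1}o'$ and
$z^{-1}o'$ is known to two sides. Making them constant leaves a single
triangle.
\end{proof}

\begin{cor}\label{aut}
If $\Out(F_k)$ has few triangles, then so does $\Aut(F_k)$.
\end{cor}

\begin{proof}
We may assume $k\geq2$. By Lemma~\ref{refine}~iii) we can make the
image in $\Out(F_k)$ constant. The triangles then have the form
$(1,g\varphi,g'\varphi')$, where $\varphi,\varphi'$ are fixed small
automorphisms and $g,g'$ are conjugations by small elements. Apply
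Proposition~\ref{free} to $(1,g,g')$.
\end{proof}

\section{Spheres and triangles in $\Out(F_n)$}\label{sec:common}

The goal of this section is

\begin{theorem}\label{few}
For every $n$, the group $\Out(F_n)$ has few triangles.
\end{theorem}

The case $n=1$ is trivial. Let $n\geq2$, and assume that the theorem
holds in smaller ranks. By Corollary~\ref{aut}, the groups $\Aut(F_k)$
with $k<n$ have few triangles.

Let $\Delta$ be a set of triangles in $\Out(F)$ with small sides. We
view the vertices $x,y,z$ of a triangle as small bases of $F$, and as
the corresponding roses. A frame, a sphere, or a subgroup is
\emph{known to} a side if its position relative to one endpoint of the
side, and hence relative to both, is known to that side. Here subgroups
are considered up to conjugacy.

\subsection{Accessible segments}
A \emph{test line} is the axis of a nontrivial element which has
bounded length in the basis $z$. We may realize it in any frame. Up to
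boundedly many possibilities, its word in $x$ is determined by $a$ and
its word in $y$ by $c$. We show that large parts of it can be made
known to the remaining side $b$.

\begin{defi}
Suppose that for each triangle we have chosen a small frame $m$ known
to $b$, and a segment of a test line in $T_m$. These segments are
\emph{accessible} if every subset of $\Delta$ has a refinement on which
they are contained in small segments of the same lines whose words are
known to $b$.
\end{defi}

From now on we suppress the dependence on the triangle. A segment which
is covered by boundedly many accessible segments is accessible, since
by (W3) two small words overlap in few ways.

\begin{prop}\label{access}
Let $m$ be a small frame known to $b$, let $\ell$ be a test line, and
let $k<n$.
\begin{enumerate}[i)]
\item Let $B$ be a small free factor of rank $k\geq 1$ which is known
to $b$. After refinement, the run of $\ell$ in $T_m^B$ is known to $b$.
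If $\ell\subset T_m^B$, this means that the periodic word of $\ell$ is
known to $b$.
\item Let $S\to m$ be a tiling, and let $\Gamma\subset S$ be a
connected union of tiles of rank $k$. Let $u\subset\ell$ be the image
of a legal path in $\Gamma$. If the parts of $u$ which come from single
tiles are accessible, then $u$ is accessible.
\end{enumerate}
\end{prop}

Note that in ii) the tiling is not assumed to be known to any side. We
first isolate the inductive step.

\begin{lemma}\label{step}
In the situation of ii), let $E$ be a longest tile of $\Gamma$. Assume
that the parts of $u$ which come from paths in $\Gamma-E$ are
accessible. Then, after refinement, either $u$ is accessible, or there
is a small free factor $B\leq\pi_1(\Gamma)$ with the following
properties.
\begin{enumerate}[i)]
\item $B$ is known to $b$.
\item Up to conjugacy, $B$ lies in a list which depends only on the
periodic word of $\ell$ in $m$.
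\item $u$ is covered by the run of $\ell$ in $T_m^B$ and boundedly many
accessible segments.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $j=N_0+1$, where $N_0$ is as in Lemma~\ref{sync}. If the path
crosses $E$ at most $2j+2$ times, then $u$ is accessible. Otherwise
discard the first $j$ and the last $j$ crossings. Let
$g_1v,\dots,g_qv$ be the images of the others, where $g_1=1$ and
$q\geq 3$.

We claim that $g_lv$ and $g_{l+1}v$ are $j$--consecutive on $\ell$.
Suppose that an occurrence $gv$ between them has the same $j$--context
as one of them. The shortest segments which witness this lie in $u$, so
they lift to legal paths in $\Gamma$. No tile of $\Gamma$ is longer
than $v$. By Lemma~\ref{sync}, the occurrence $gv$ also comes from a
crossing of $E$, which is a contradiction.

Let $B$ be the closure of the transitions $g_l^{-1}g_{l+1}$. It is
contained in $\pi_1(\Gamma)$, and it is the closure of at most $n$ of
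the transitions. The corresponding segments from $g_lv$ to $g_{l+1}v$
are accessible. So after refinement they lie in small words known to
$b$. Lemma~\ref{transitions}, applied to these words, shows that $B$ is
small and gives i). To obtain ii), apply the same lemma to the word of
$\ell$. Boundedly many periods suffice for this. Indeed, if $v$ is
longer than a period, all transitions lie in the stabilizer of $\ell$
and $B$ is its closure. Otherwise $j$--consecutive occurrences are at
most one period apart.

Let $p$ be the midpoint of $v$. The translates of $[g_1p,g_qp]$ under
the group generated by the $g_l$ form a tree without leaves. This tree
is the minimal subtree of that group, so it lies in $T_m^B$. Each
segment $[g_lp,g_{l+1}p]$ projects to a closed path in $T_m^B/B$, so it
contains a natural vertex. Hence the run of $\ell$ contains
$[g_2p,g_{q-1}p]$. The rest of $u$ crosses $E$ boundedly often, which
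gives iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{access}]
We use induction on $k$. Part ii) is clear for $k=0$. For general $k$
it follows from part i) in ranks at most $k$, by Lemma~\ref{step} and
induction on the number of tiles of $\Gamma$. So it remains to prove i)
in rank $k$, assuming both parts in smaller ranks. If $k=1$, then
$\ell$ is the axis of $B$ or overlaps it in few periods, and
Lemma~\ref{refine}~i) applies. Assume that $k\geq2$.

If $\ell\not\subset T_m^B$, then the ends $\xi_\pm$ of $\ell$ lie
outside $\partial B$. The run and the element
$\gamma_m(\xi_-)^{-1}\gamma_m(\xi_+)$ determine each other up to
boundedly many possibilities. So by Theorem~\ref{gates} it suffices to
make the run known to $b$ in one of the frames $x$, $y$. If
$\ell\subset T_m^B$, this is obvious.

\smallskip
First work in the frame $x$. Extend $\Gamma=T_x^B/B$ to a tiling of $x$
by attaching loops. The tiles of $\Gamma$ are its natural edges, so
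they are known to $b$. Let $u$ be the run, or, if $\ell\subset T_x^B$,
a part of it with three periods. For any tile $E$, the components of
$\Gamma-E$ have rank less than $k$. So Lemma~\ref{step} applies. If it
yields a free factor other than $B$, this factor has smaller rank, and
$u$ is accessible by induction.

If $u$ is accessible we are done. Indeed, a finite run lies in a list
determined by any small word containing it, by Lemma~\ref{runs}~ii). In
the infinite case, the generator of the stabilizer of $\ell$ is the
transition between adjacent occurrences of its period, and
Lemma~\ref{transitions} applies.

The only other possibility is that Lemma~\ref{step} yields $B$ itself.
Then by part ii) of that lemma we can make $B$ known to $a$. Repeating
the argument in the frame $y$, we are either done or can make $B$ known
to $c$.

\smallskip
So assume that $B$ is known to all three sides. Suppose first that the
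run is finite. For $\xi\in\{\xi_-,\xi_+\}$ and $p\in\{x,y,z\}$,
conjugate the basis $p|B$ by $\gamma_p(\xi)$. For each $\xi$, the three
resulting bases of $B$ form a triangle in $\Aut(F_k)$. By
Theorem~\ref{gates} and Corollary~\ref{small}, its sides are small, and
each of them lies in a list which depends only on the corresponding
side of $(x,y,z)$. By Lemma~\ref{refine} we can make both triangles
constant.

Next consider $\gamma_z(\xi_-)^{-1}\gamma_z(\xi_+)$ as a word in $z|B$.
By Lemma~\ref{runs}~iii) it lies in a list which depends only on the
position of $B$ relative to $z$. This position is known to $a$ and $c$,
so we can make the word constant. Now the two conjugates of $x|B$
differ by a constant inner automorphism of $F_k$. Since $k\geq2$, it
follows that $\gamma_x(\xi_-)^{-1}\gamma_x(\xi_+)$ is a constant word
in $x|B$. So the run can be made known to $b$.

Finally suppose that $\ell\subset T_x^B$. Make the triangle
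$(x|B,y|B,z|B)$ in $\Out(F_k)$ constant. The periodic word of $\ell$ in
$z|B$ can be made known to $a$ and $c$, and hence constant. Then its
word in $x|B$ is constant as well.
\end{proof}

\subsection{A central frame}
Let $m$ be a frame. Choose a vertex $o\in T_m$ which minimizes the sum
of the displacements of the elements of the basis $z$. It defines a
tiling $z\to m$. Two of the $2n$ half-edges of $z$ are
\emph{equivalent} if their images begin with the same edge. By
minimality, no equivalence class has more than $n$ elements. In
particular, there is a legal turn.

Given an $F$--invariant set of segments in $T_m$, define the
\emph{weight} of a segment as the largest number of disjoint members of
the set which it contains.

\begin{lemma}\label{unfold}
For bounded $M\geq2$, the map $z\to m$ factors through a tiling
$S\to m$ without vertices of valence one, all of whose tiles have
bounded weight, such that either $S=z$ or some tile has weight at least
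$M$.
\end{lemma}

\begin{proof}
Factor $z\to m$ into Stallings folds of unit edges,
$z=S_0\to S_1\to\dots\to m$. Cut each $S_l$ into tiles at its branch
points and at the image of the vertex of $z$. A tile of $S_l$ crosses
each edge of $S_{l+1}$ at most twice. So it is a bounded concatenation
of subwords of tiles of $S_{l+1}$. The tiles of $m$ have weight at most
one. Take the last $S_l$ with a tile of weight at least $M$, or $S_0$
if there is none.
\end{proof}

Call a segment of a test line \emph{short} if it has boundedly many
periods.

\begin{lemma}\label{anchor}
Let $m$ be a small frame with an edge $\sigma$, both known to $b$, and
let $K\geq 2$ be bounded. There is a segment $v\subset T_m$ with at
least $K$ $\sigma$--edges such that every short segment containing no
translate of $v$ is accessible.
\end{lemma}

\begin{proof}
Let the weight count $\sigma$--edges. Proposition~\ref{access}~ii), for
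the identity tiling of $m$, shows that segments of bounded weight are
accessible. Apply Lemma~\ref{unfold} with $M=K$. If $S=z$, all short
segments have bounded weight, and any $v$ will do. Otherwise let $v$ be
the image of a tile $E$ of weight at least $K$.

A short segment is a bounded concatenation of subwords of images of
edges of $z$, and these lift to legal paths in $S$. If the segment
contains no translate of $v$, each of these paths consists of at most
two parts of $E$ and a path in $S-E$. The components of $S-E$ have rank
less than $n$, and all tiles have bounded weight. So
Proposition~\ref{access}~ii) applies.
\end{proof}

\begin{prop}\label{central}
After refinement, there is a small frame $m$ known to $b$ in which
every short segment that is not both $x$--long and $y$--long is
accessible.
\end{prop}

\begin{proof}
Apply Proposition~\ref{chain} to a tiling $x\to y$ which depends only
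on $b$. For $1\leq i\leq N$, let $v_i$ be the segment constructed in
Lemma~\ref{anchor} for $m_i$, $\sigma_i$ and $K$. Each $v_i$ is
$x$--long or $y$--long. Since $\sigma_1$ is an edge of $x$, the segment
$v_1$ is $x$--long. Similarly $v_N$ is $y$--long. If $N=1$ we take
$m=m_1$. Otherwise there is an $i$ such that $v_i$ is $x$--long and
$v_{i+1}$ is $y$--long. After refinement, $i$ is constant. Put $m=m_i$.

A short segment in $T_m$ which is not $x$--long contains no translate
of $v_i$, so it is accessible. Let $u$ be a short segment which is not
$y$--long. The sphere $\sigma_{i+1}$ is an edge of both $m_i$ and
$m_{i+1}$. The parts of $u$ before its first and after its last
$\sigma_{i+1}$--edge are accessible by Proposition~\ref{access}~ii).
The middle part corresponds to a short segment in $T_{m_{i+1}}$ with
the same sets $\partial^\pm$. That segment is not $y$--long, so it is
accessible. Take a known word in $m_{i+1}$ which contains it, cut it at
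its extreme $\sigma_{i+1}$--edges, and rewrite the result in $m_i$.
This word is small, it is known to $b$, and it contains the middle part
of $u$.
\end{proof}

\subsection{A common sphere}
We recover a sphere from the way in which test lines cross it. Let
$z\to S\to m$ be as in Lemma~\ref{unfold}. Let $\rho$ be the sphere
dual to a tile of $S$, and let $E\subset T_S$ be a lift of this tile.
Call a test line \emph{legal} if it is legal for $z\to m$. If $gE$ and
$g'E$ are successive $\rho$--edges on a legal test line, we call
$g^{-1}g'$ a \emph{passage}. As part of a passage we also record which
endpoints of $gE$ and $g'E$ coincide in $T_\rho$.

\begin{lemma}\label{passages}
The tree $T_\rho$ and its edge $E$ are determined by boundedly many
passages. If these are small, there is a small basis adapted to $\rho$.
\end{lemma}

\begin{proof}
Call a turn of $z$ \emph{allowed} if it belongs to a perfect matching
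of the half-edges by legal turns. Since no equivalence class has more
than $n$ elements, every turn between a half-edge in a fixed largest
class and a half-edge outside it is allowed. So the allowed turns
connect all half-edges. A perfect matching is a union of loops. It
follows that every allowed path closes up to an allowed loop after
adding at most $2n$ edges, and that from any oriented edge every edge
of $z$ can be reached by an allowed path with at most $2n$ edges.

Fix a vertex $V$ of $T_\rho$. Join two edges at $V$ if they are
successive on an allowed path with at most $10n$ edges of $z$. Such a
path lies on a legal test line. We claim that the resulting graph is
connected. Cut $T_z$ at the preimages of the midpoints of the edges of
$T_\rho$, and consider a component which lies over $V$. From each of
its points, cut points can be reached in both directions by allowed
paths with at most $2n+2$ edges. All cut points reached in this way
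from one point give the same component of our graph. This component
does not change across an allowed turn. So all cut points in the
boundary of the component of $T_z$ give the same component of the
graph. A path in $T_z$ whose image leaves $V$ through an edge can only
return through that edge. The claim follows.

If $\rho$ separates, the passages at the two endpoints of $E$ therefore
generate their stabilizers. Otherwise some passage $t$ carries one
endpoint of $E$ to the other. After multiplication by $t^{\pm1}$ as
prescribed by the recorded endpoints, the passages generate the
stabilizer of that endpoint. In both cases each vertex group is the
closure of at most $n$ of these generators. The vertex groups, together
with $t$, determine $T_\rho$ and $E$. The last assertion follows from
Corollary~\ref{small}~iii).
\end{proof}

\begin{prop}\label{common}
After refinement, there is a sphere which is known to all three sides
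and has a small adapted basis.
\end{prop}

\begin{proof}
Let $m$ be as in Proposition~\ref{central}. Define the weight using the
set of segments which are both $x$--long and $y$--long. Then short
segments of bounded weight are accessible. Apply Lemma~\ref{unfold}
with $M=3$. If $S=z$, let $E$ be a lift of a longest tile and let $v$
be its image. Otherwise let $E$ be a lift of a tile of weight at least
three. Its image contains disjoint segments $v_-,v,v_+$, in this order,
each of which is both $x$--long and $y$--long. Let $\rho$ be the sphere
dual to $E$.

In both cases there is a bounded number $j$ such that a segment with
$j$ disjoint translates of $v$ is not a concatenation of $N_0$ subwords
of tiles. By Lemma~\ref{sync} this has the following consequence.
\begin{enumerate}[$(*)$]
\item If two occurrences of $v$ on legal test lines have the same
$j$--context, and one of them comes from a $\rho$--edge, then so does
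the other.
\end{enumerate}
So passages are transitions between $j$--consecutive occurrences of
$v$. Choose boundedly many passages as in Lemma~\ref{passages}. The
corresponding segments consist of two $\rho$--edges and a path in the
complement of the tile $E$. They are accessible by
Proposition~\ref{access}~ii). By Lemma~\ref{transitions}, after
refinement, the tuple of passages is known to $b$ up to conjugation,
and it has a small conjugate. Thus $\rho$ is known to $b$ and has a
small adapted basis.

If $S=z$, then $\rho$ is an edge of $z$, so it can be made known to $a$
and $c$. Assume that $S\neq z$. We show that $\rho$ can be made known
to $a$; the proof for $c$ is the same with $y$ in place of $x$.

Let $\eta_\pm$ be an edge of $T_x$ which separates $\partial^-v_\pm$
from $\partial^+v_\pm$. We orient it so that
\begin{equation}\label{nest}
\partial^-v_\pm\ \subset\ \partial^-\eta_\pm\ \subset\
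\partial F\setminus\partial^+v_\pm .
\end{equation}
Let $w\subset T_x$ be the segment from $\eta_-$ to $\eta_+$. The
inclusions \eqref{nest} imply the following. The $\rho$--edges $gE$ of
a legal line give occurrences $gw$ on that line in $T_x$, in the same
order. Conversely, any line which contains $gw$ in $T_x$ contains $gv$
in $T_m$, and disjoint occurrences of $w$ give disjoint occurrences of
$v$, in the same order.

Hence occurrences of $w$ with the same $j$--context give occurrences of
$v$ with the same $j$--context. By $(*)$, successive $\rho$--edges on a
legal test line give $j$--consecutive occurrences of $w$. Each such
pair lies within boundedly many periods of the line. After refinement,
the words of the chosen test lines in $x$ are known to $a$.
Lemma~\ref{transitions} and Lemma~\ref{passages} now show that $\rho$
can be made known to $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{few}]
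Let $\rho$ be as in Proposition~\ref{common}. For $p\in\{x,y,z\}$
choose a basis $p'$ adapted to $\rho$, of least size relative to $p$,
and depending only on the position of $\rho$ relative to $p$. Then
$p^{-1}p'$ is small and known to two sides, so we can make it constant.
Thus we may assume that $x,y,z$ are adapted to $\rho$. We may also
assume that the order and the orientations of the basis elements match,
and that the ranks of the vertex groups are constant. Conjugate the
three bases by small elements so that they are adapted to the same edge
of $T_\rho$.

The restrictions to a vertex group form a triangle in $\Aut(F_k)$ with
$k<n$. Its sides are small and known to $a$, $b$ and $c$. By
Lemma~\ref{refine}~iii) we can make it constant. If $\rho$ separates,
doing this for both vertex groups leaves a single triangle. Otherwise
the three stable letters differ by small elements of the vertex group.
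These form a triangle in $F_{n-1}$, which we make constant by
Proposition~\ref{free}. Again a single triangle remains.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Elements in the ball of radius $2r$ in $\Out(F_n)$ are small. By
Theorem~\ref{few}, there is a polynomial $P$ such that
\[\langle f_1*f_2,f_3\rangle\leq P(r)\|f_1\|_2\|f_2\|_2\|f_3\|_2\]
for all characteristic functions of subsets of this ball. The ball has
at most exponential size. So, up to a negligible remainder, a
nonnegative function on it has $O(r)$ dyadic level sets. After
enlarging $P$, we conclude that
$\|f_1*f_2\|_2\leq P(r)\|f_1\|_2\|f_2\|_2$ whenever $f_1$ and $f_2$ are
both supported in the ball of radius $r$. We may take $P(r)=Cr^d$ for
$r\geq1$.

Let $f$ be supported in the ball of radius $r$, and let $\lambda(f)$ be
the operator of convolution by $f$. Put $g_0=f^**f$ and
$g_{l+1}=g_l*g_l$. Then $\|g_0\|_2\leq P(r)\|f\|_2^2$ and
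$\|g_{l+1}\|_2\leq P(2^{l+1}r)\|g_l\|_2^2$. Since the canonical trace
is faithful,
\[\|\lambda(f)\|^2=\lim_{l\to\infty}\|g_l\|_2^{2^{-l}}
\leq\|g_0\|_2\prod_{l\geq1}P(2^lr)^{2^{-l}}
\leq4^dP(r)^2\|f\|_2^2 .\]
This is the rapid decay property.
\end{proof}

\end{document}
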